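\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\ind}[1]{{\mathbb I}_{#1}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Hardy's Estimate for Fourier Partial Sums Is Not Sharp}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and Principal Inequalities}

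The subject of this paper is the rate at which the Fourier series of an integrable function can diverge. Hardy \cite{hardy} proved in 1913 that the partial sums satisfy $S_nf(x)=o(\log n)$ almost everywhere. The logarithm counts the scales in the Dirichlet kernel, each of which is estimated separately. It has been an open question whether this is best possible. We show that it is not.

In the phase plane, $S_nf(x)$ is made up of one tile of each scale, and these tiles are located at the point $(x,n)$. The orthogonality principle of Barrionuevo and Lacey \cite{bl} bounds the total length of disjoint tiles with large coefficients in terms of $\norm f_2^2$. For a function of $L^1$ norm one, viewed at $K$ scales, that quantity can be as large as $2^K$. It leaves open the possibility that for most $x$ there is an $n$ at which all $K$ coefficients are large. We rule this out by a principle of a different kind, which rests on the fact that a product of characters is a character.

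We formulate the principle first, and then its two consequences for Fourier series. Iterated logarithms are defined by $\log_1t:=\log(e+t)$ and $\log_{j+1}t:=\log_1\log_jt$. Fix $0<a<1$ and put
\[
\eps_K:=(\log_3K)^{-a}.
\]
The letter $C$ denotes constants that depend only on $a$. For a half--open interval $I$, let $\D_k(I)$ be its partition into $2^k$ equal intervals, and let $J_k(x)$ be the member of $\D_k(I)$ containing $x$. The right and left halves of $J$ are $J_+$ and $J_-$.

\begin{definition}\label{d.mart}
Let $\Gamma$ be a finite abelian group. A {\sl martingale of measures} of depth $K$ over $I$ is a family of complex measures $\mu_J$ on $\Gamma$, indexed by $J\in\D_k(I)$, $0\le k\le K$, such that $\norm{\mu_J}\le1$ for all $J$, and $\mu_J=\frac12(\mu_{J_+}+\mu_{J_-})$ when $k<K$. For characters $\chi$ of $\Gamma$ and $x\in I$ set
\[
d_J(\chi):=\frac12\int_\Gamma\chi\;d(\mu_{J_+}-\mu_{J_-}),\qquad
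V(x):=\max_\chi\sum_{k=0}^{K-1}\abs{d_{J_k(x)}(\chi)}.
\]
\end{definition}

\begin{theorem}\label{t.principle}
There is a $K_0=K_0(a)$ such that if $K\ge K_0$ and $\#\Gamma\le4^K$, then every martingale of measures of depth $K$ satisfies
\[
\abs{\{x\in I\mid V(x)>\eps_KK\}}\le e^{-\sqrt K}\abs I.
\]
\end{theorem}

The trivial bound is $V\le K$. The example in the last section shows that the trivial bound has the right order for a group of size $2^{8K^2}$, even if only $2^K$ of its characters are used.

Let $\TT=\RR/\ZZ$ and $S_n\mu(x):=\sum_{\abs m\le n}\widehat\mu(m)e^{2\pi imx}$. Our main result is this.

\begin{theorem}\label{t.hardy}
For every finite complex measure $\mu$ on $\TT$ and every $t>0$,
\[
\Bigl\lvert\Bigl\{x\in\TT\Bigm|\sup_{n\ge2}\frac{(\log_4n)^a}{\log n}\abs{S_n\mu(x)}>t\Bigr\}\Bigr\rvert\le C\,\frac{\norm\mu}t.
\]
In particular, for every $f\in L^1(\TT)$ and every $0<a<1$,
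\[
S_nf(x)=o\Bigl(\frac{\log n}{(\log\log\log\log n)^a}\Bigr)\qquad\text{for almost every $x$.}
\]
\end{theorem}

Exchanging the roles of space and frequency gives a convergence theorem. Let $\omega(f,t):=\sup_{\abs s\le t}\norm{f(\cdot+s)-f}_1$.

\begin{theorem}\label{t.dini}
If $f\in L^1(\TT)$ and
\begin{equation}\label{e.dini}
\int_0^1\frac{\omega(f,t)}{(\log_4(1/t))^a}\;\frac{dt}t<\infty,
\end{equation}
then $S_nf\to f$ almost everywhere.
\end{theorem}

The classical sufficient condition, which comes from Dini's test, is \eqref{e.dini} without the denominator. Thus that condition is not sharp either. For instance, Theorem~\ref{t.dini} applies whenever $\omega(f,t)=O\bigl(\prod_{j=1}^4(\log_j(1/t))^{-1}\bigr)$. This class is not contained in $L\log L$, as one sees from a decreasing function equal to $(x\log(1/x))^{-1}\prod_{j=1}^4(\log_j(1/x))^{-1}$ for small $x>0$.

For the history of these two questions see \cite{zygmund,konyagin.icm,masyutin}. In the opposite direction, Konyagin \cite{konyagin} showed that no rate which is $o(\sqrt{\log n/\log\log n})$ bounds the partial sums of all integrable functions; see also \cite{gabdullin}, and \cite{bochkarev} for the Walsh system. Our gain is small, and a wide gap remains. The closest positive result is the recent proof \cite{openai} that Carleson's theorem \cite{carleson} extends to $L\log L$. That proof also uses a dyadic model and sums of frequencies. Its main estimate is linear in the logarithm of the height of the function, and for $K$ scales this is the order of Hardy's bound. We do not use it, and we do not obtain an Orlicz class larger than $L\log L$.

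Several devices below are borrowed. Averaging over dyadic grids is due to Petermichl \cite{petermichl}. The partitions in Lemma~\ref{l.growth} are built as in the weak regularity lemma of Frieze and Kannan \cite{fk}. Ben-Sasson and Ron-Zewi \cite{bz} compare the growth of iterated sums of a large spectrum with the size of the group. Tao \cite{tao} used a regularity lemma to improve on the trivial sum over scales for a different singular integral.

\section{Proofs of Theorems}

Theorem~\ref{t.principle} is proved by showing that a certain bounded quantity would have to grow too quickly. The growth comes from the following Lemma, for which we need some notation.

Write $\D_k=\D_k([0,1))$, and let $E_k$ be conditional expectation with respect to $\D_k$. Put $h_J:=\ind{J_+}-\ind{J_-}$ and $r_k:=\sum_{J\in\D_k}h_J$. The average of $F$ over $J$ is $\av F_J$, and $\norm F_J:=\av{\abs F^2}_J^{1/2}$. Given an integer $R\ge22$, let $B:=\lceil\exp(R^{4R+1})\rceil$. Given also an integer $\ell\ge B^{21}$, set
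\begin{equation}\label{e.par}
p:=B^4\ell,\qquad l_i:=R^{4i}p\quad(0\le i\le R),\qquad L:=l_R\le B^5\ell.
\end{equation}

Let $b:[0,1)\to\Gamma$ be measurable, and let $G$ be a nonempty union of intervals of $\D_K$. Suppose that a character $\chi_x$ is assigned to each $x\in G$, and is constant on these intervals. Put
\[
F_x(y):=\chi_x(b(y)),\qquad d_j(x):=\av{r_jF_x}_{J_j(x)}.
\]
Call $j$ {\sl stable} for $x$ if
\begin{equation}\label{e.stable}
\norm{E_{j+B^5\ell}F_x-E_{j+\ell}F_x}_{J_j(x)}\le B^{-2}.
\end{equation}
Let $c_j(x):=\abs{d_j(x)}$ if $x\in G$ and $j$ is stable for $x$, and $c_j(x):=0$ otherwise. Finally, for $z\in\Gamma$ and nonempty $A\subset\Gamma$, define
\[
e_z(x):=\ind G(x)\chi_x(z),\qquad \psi_A:=\frac1{\#A}\sum_{z\in A}e_z,\qquad
\Phi_k:=\max_{J\in\D_k}\max_A\,(\#A)^{1/p}\norm{\psi_A}_J^2.
\]
Then $e_{z+v}=e_ze_v$, and
\begin{equation}\label{e.Phi}
\abs G\le\Phi_0\le\Phi_1\le\dots\le\Phi_K\le(\#\Gamma)^{1/p}.
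\end{equation}

\begin{lemma}\label{l.growth}
Suppose that $k+L\le K$ and
\begin{equation}\label{e.rich}
\sum_{k\le j<k+l_i}c_j(x)\ge\frac{5l_i}R,\qquad x\in G,\quad1\le i\le R.
\end{equation}
Then $\Phi_{k+l_i}\ge\exp(Rl_i/p)\,\Phi_k$ for some $0\le i\le R$.
\end{lemma}

\begin{proof}
Informally, a large $d_j$ means that $b(y)$ helps to predict the binary digit $r_j(y)$. We show that the prediction survives when an element $z$ of a set extremal for $\Phi_k$ is added to $b(y)$. A single element of $\Gamma$ can predict well only for exponentially few $y$. So the sums $z+b(y)$ form a much larger set, and this set competes in the definition of $\Phi$.

Assume that the conclusion fails. Let $I\in\D_k$ and $\Sigma\subset\Gamma$ attain $\Phi_k$, and put $\lambda:=\norm{\psi_\Sigma}_I^2>0$. In this proof $J$ always denotes an interval of $\D_j$ contained in $I$, with $k\le j\le k+L$. Write $\pi(A):=\#A/\#\Sigma$. Since $\Phi_{k+L}\le\exp(RL/p)\Phi_k\le B\Phi_k$, we have
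\begin{equation}\label{e.max}
\norm{\psi_A}_J^2\le B\lambda\,\pi(A)^{-1/p},\qquad \emptyset\ne A\subset\Sigma.
\end{equation}

\smallskip{\sl Partitions.}
Say that $A$ is {\sl regular} on $J$ if
\begin{equation}\label{e.reg}
\frac1{\#A}\sum_{z\in A}\abs{\re\av{(e_z-\psi_A)\phi}_J}\le B^{-8}\sqrt\lambda\,\norm\phi_J\qquad\text{for all $\phi\in L^2(J)$.}
\end{equation}
If this fails for some $\phi$, let $A_+$ consist of those $z\in A$ for which the real part is positive, and let $A_-:=A\setminus A_+$. The real parts sum to zero, so both sets are nonempty. The left side of \eqref{e.reg} is at most $\norm\phi_J\sum_\pm\frac{\#A_\pm}{\#A}\norm{\psi_{A_\pm}-\psi_A}_J$. Therefore
\begin{equation}\label{e.energy}
\sum_\pm\frac{\#A_\pm}{\#A}\norm{\psi_{A_\pm}}_J^2-\norm{\psi_A}_J^2
=\sum_\pm\frac{\#A_\pm}{\#A}\norm{\psi_{A_\pm}-\psi_A}_J^2\ge B^{-16}\lambda.
\end{equation}

Let $D:=B^{21}\le p$. We construct a partition $\mathcal P_J$ of $\Sigma$ for each $J$, in which every class has an address, a word in the letters $\pm$ of length at most $D$. On $I$ start from the single class $\Sigma$, with empty address. On any other $J$ start from the partition of its parent. As long as some class is not regular on $J$ and has an address shorter than $D$, split it as above, appending the corresponding sign to the address. The result is $\mathcal P_J$. It has at most $2^D$ classes. For each word $w$ of length $D$, exactly one class $A(J,w)\in\mathcal P_J$ has an address which is an initial segment of $w$.

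Let $\PP$ be the uniform probability on pairs $(z,y)\in\Sigma\times I$, with expectation $\EE$. Write $J_j=J_j(y)$, and let $A_j$ be the class of $\mathcal P_{J_j}$ that contains $z$. The rectangles $A\times J$, with $J\in\D_j$ and $A\in\mathcal P_J$, are the atoms of a filtration. By \eqref{e.max} and H\"older's inequality,
\begin{equation}\label{e.four}
\EE\norm{\psi_{A_{k+L}}}_{J_{k+L}}^4\le B^2\lambda^2\max_J\sum_{A\in\mathcal P_J}\pi(A)^{1-2/p}\le B^2\lambda^22^{2D/p}\le4B^2\lambda^2.
\end{equation}
Passing from an interval to its two halves preserves the mean of $\norm{\psi_A}_J^2$, while each split increases it as in \eqref{e.energy}. So the expected length of the address of $A_{k+L}$ is at most $2B^{17}$. A class of $\mathcal P_J$ which is not regular on $J$ has an address of length $D$. Hence
\begin{equation}\label{e.irreg}
\PP(\text{$A_j$ is not regular on $J_j$})\le2B^{-4}.
\end{equation}

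\smallskip{\sl Weights.}
To each class $A$ in this construction we attach a function $W$ on the current interval, with $0\le W\le\abs{\psi_A}^2$. Begin with $W=\abs{\psi_\Sigma}^2$. On passing to a subinterval, restrict $W$. When $A$ is split, give $A_\pm$ the weight
\[
W\,\abs{\psi_{A_\pm}}^2\Big/\Bigl(\frac{\#A_+}{\#A}\abs{\psi_{A_+}}^2+\frac{\#A_-}{\#A}\abs{\psi_{A_-}}^2\Bigr).
\]
Here and below $0/0=0$. The denominator is at least $\abs{\psi_A}^2\ge W$, so the required bound persists. The two new weights, averaged in the proportions $\#A_\pm/\#A$, give back $W$. Let $W_{J,A}$ be the weight of $A\in\mathcal P_J$. Then
\begin{equation}\label{e.W}
\sum_{A\in\mathcal P_J}\pi(A)W_{J,A}=\abs{\psi_\Sigma}^2\qquad\text{on $J$.}
\end{equation}
Put $Z_{J,A}:=\lambda^{-1}\av{W_{J,A}}_J$. The variables $Z_j:=Z_{J_j,A_j}$ form a nonnegative martingale. Let $Z:=Z_{k+L}$, and set $Z_j:=Z$ for $j>k+L$. By \eqref{e.W} and \eqref{e.four},
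\begin{equation}\label{e.Z}
\EE Z=1,\qquad \EE Z^2\le4B^2.
\end{equation}

\smallskip{\sl Prediction.}
Let $t_j:=\overline{d_j}/\abs{d_j}$ where $c_j>0$, and $t_j:=0$ elsewhere. For $J\in\D_j$ and $A\in\mathcal P_J$ put $\phi_{J,A}:=t_jW_{J,A}/\psi_A$. Then $\abs{\phi_{J,A}}^2\le W_{J,A}$, so that
\begin{equation}\label{e.phi}
\norm{\phi_{J,A}}_J^2\le\lambda Z_{J,A}.
\end{equation}
Define two functions from $\Gamma$ to $[-1,1]$ by
\[
s_{J,A}(v):=\frac{\re\av{e_vt_jW_{J,A}}_J}{\lambda Z_{J,A}},\qquad
q_{J,A}(u):=\theta\Bigl(\frac{\re\av{e_u\phi_{J,A}}_J}{\lambda Z_{J,A}}\Bigr),
\]
where $\theta(t)$ is the point of $[-1,1]$ nearest to $t$. Consider the random variables
\[
r_j=r_j(y),\qquad s_j:=s_{J_j,A_j}(b(y)),\qquad q_j:=q_{J_j,A_j}(z+b(y)).
\]
We claim that
\begin{equation}\label{e.predict}
\EE\Bigl[Z\sum_{k\le j<k+l_i}r_jq_j\Bigr]\ge\frac{4l_i}R,\qquad1\le i\le R.
\end{equation}

First compare $q_j$ with $s_j$. Suppose that $A$ is regular on $J$ and $Z_{J,A}\ge B^{-8}$. Apply \eqref{e.reg} to $e_v\phi_{J,A}$ and use \eqref{e.phi}. For every $v\in\Gamma$ this gives
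\[
\frac1{\#A}\sum_{z\in A}\abs{q_{J,A}(z+v)-s_{J,A}(v)}\le B^{-8}Z_{J,A}^{-1/2}\le B^{-4}.
\]
Since $\abs{q_j-s_j}\le2$, it follows with \eqref{e.irreg} that $\EE[\abs{q_j-s_j}^2\ind{\{Z_j\ge B^{-8}\}}]\le10B^{-4}$. Also $\EE[Z\ind{\{Z_j<B^{-8}\}}]\le B^{-8}$, by the martingale property. By Cauchy--Schwarz and \eqref{e.Z},
\begin{equation}\label{e.qs}
\EE[Z\abs{q_j-s_j}]\le2\sqrt{10}\,B^{-1}+2B^{-8}\le8/B.
\end{equation}

Next we estimate $\EE[Zr_js_j]$. Fix an atom $A\times J$ of level $j$ with $Z_{J,A}>0$; the other atoms contribute nothing. For $y\in J$ let $\tau(y)$ be the average of $Z(z,y)$ over $z\in A$. Then
\begin{equation}\label{e.atom}
\EE[Zr_js_j\mid A\times J]=\frac1{\lambda Z_{J,A}}\re\frac1{\abs J}\int_{J\cap G}t_j(x)W_{J,A}(x)\av{\tau r_jF_x}_J\;dx.
\end{equation}
The function $\tau$ has mean $Z_{J,A}$ on $J$. It is constant on the intervals of $\D_{k+L}$, and $k+L\le j+B^5\ell$. Thus
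\begin{align*}
\av{\tau r_jF_x}_J-Z_{J,A}d_j(x)={}&\av{(E_{j+\ell}\tau-Z_{J,A})r_jE_{j+\ell}F_x}_J\\
&+\av{(\tau-Z_{J,A})r_j(E_{j+B^5\ell}F_x-E_{j+\ell}F_x)}_J.
\end{align*}
If $t_j(x)\ne0$, then \eqref{e.stable} holds, and the right side has modulus at most $\norm{E_{j+\ell}\tau-Z_{J,A}}_J+B^{-2}\norm\tau_J$. Hence \eqref{e.atom} is at least
\[
\lambda^{-1}\av{W_{J,A}c_j}_J-\norm{E_{j+\ell}\tau-Z_{J,A}}_J-B^{-2}\norm\tau_J.
\]
Now $E_{j+\ell}\tau(y)$ is the average of $Z_{j+\ell}(z,y)$ over $z\in A$. Averaging over the atoms, and using \eqref{e.W} and \eqref{e.Z}, we get
\[
\EE[Zr_js_j]\ge\lambda^{-1}\av{\abs{\psi_\Sigma}^2c_j}_I-\bigl(\EE\abs{Z_{j+\ell}-Z_j}^2\bigr)^{1/2}-2/B.
\]
Sum this over $k\le j<k+l_i$. By \eqref{e.rich} the first terms add up to at least $5l_i/R$. Orthogonality of martingale differences gives $\sum_j\EE\abs{Z_{j+\ell}-Z_j}^2\le4B^2\ell$, so the square roots add up to at most $2B\sqrt{\ell l_i}\le2l_i/B$. With \eqref{e.qs}, the left side of \eqref{e.predict} is at least $5l_i/R-12l_i/B$. As $B\ge12R$, the claim follows.

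\smallskip{\sl Counting.}
Let $\QQ$ be the probability with density $Z$ with respect to $\PP$. Let $\nu$ be the first $j\in[k,k+L)$ with $\abs{q_j}\ge1/R$, and $\nu:=\infty$ if there is none. Choose $1\le i\le R$ with
\[
\QQ(k+l_{i-1}\le\nu<k+l_i)\le1/R.
\]
This event contributes at most $l_i/R$ to \eqref{e.predict}, and so do the terms with $j<\nu$. Therefore the variable
\[
X:=\ind{\{\nu<k+l_{i-1}\}}\sum_{\nu\le j<k+l_i}r_jq_j
\]
has $\QQ$--expectation at least $2l_i/R$. Since $X\le l_i$, we have $\QQ(X\ge l_i/R)\ge1/R$. By optional stopping, $\QQ(\min_jZ_j<1/(2R))\le1/(2R)$. So the event
\[
\mathcal E:=\{X\ge l_i/R\}\cap\{\min_jZ_j\ge1/(2R)\}
\]
has $\QQ(\mathcal E)\ge1/(2R)$. By Cauchy--Schwarz and \eqref{e.Z}, $\PP(\mathcal E)\ge(4RB)^{-2}\ge B^{-3}$.

Divide $\mathcal E$ according to the value of $\nu$, the sign $\sigma$ of $q_\nu$, and the address of $A_{k+L}$, completed by plus signs to a word $w$ of length $D$. One part has probability at least $B^{-3}2^{-D-1}L^{-1}$, which exceeds $2^{-p}$ because $D\le p/B^4$ and $L\le Bp$. Fix these $\nu$, $\sigma$ and $w$. There is a $J\in\D_\nu$ such that this part occupies a proportion at least $2^{-p}$ of $\Sigma\times J$. On this part $A_j=A(J_j,w)$ for all $j$. Put $A:=A(J,w)$, so that $Z_{J,A}\ge1/(2R)$, and define
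\begin{gather*}
\Sigma':=\{u\in\Gamma\mid\sigma q_{J,A}(u)\ge1/R\},\\
Y(u):=\Bigl\{y\in J\Bigm|\sum_{\nu\le j<k+l_i}r_j(y)\,q_{J_j(y),A(J_j(y),w)}(u)\ge l_i/R\Bigr\}.
\end{gather*}
For fixed $u$, the coefficient of $r_j(y)$ depends only on $J_j(y)$ and is bounded by one. Azuma's inequality gives $\abs{Y(u)}\le\exp(-l_i/(2R^2))\abs J$. Each pair $(z,y)$ of the chosen part with $y\in J$ has $z+b(y)\in\Sigma'$ and $y\in Y(z+b(y))$. For fixed $y$ the map $z\mapsto z+b(y)$ is one to one. Hence
\begin{equation}\label{e.count}
2^{-p}\,\#\Sigma\le\sum_{u\in\Sigma'}\frac{\abs{Y(u)}}{\abs J}\le\exp\Bigl(-\frac{l_i}{2R^2}\Bigr)\#\Sigma'.
\end{equation}

The definition of $\Sigma'$ shows that $\abs{\av{\psi_{\Sigma'}\phi_{J,A}}_J}\ge\lambda Z_{J,A}/R$. By \eqref{e.phi},
\[
\norm{\psi_{\Sigma'}}_J^2\ge\lambda Z_{J,A}/R^2\ge\lambda/(2R^3).
\]
Combine this with \eqref{e.count}, and recall that $\nu<k+l_{i-1}$ and $l_i=R^4l_{i-1}$. We find that
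\[
\Phi_{k+l_{i-1}}\ge(\#\Sigma')^{1/p}\norm{\psi_{\Sigma'}}_J^2\ge\frac1{4R^3}\exp\Bigl(\frac{R^2l_{i-1}}{2p}\Bigr)\Phi_k\ge\exp\Bigl(\frac{Rl_{i-1}}p\Bigr)\Phi_k,
\]
since $l_{i-1}\ge p$ and $R\ge22$. This contradicts our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.principle}]
We may take $I=[0,1)$. For $J\in\D_K$ write $\frac12\mu_J=\sum_{m=0}^3i^m\mu_{J,m}$, with positive measures $\mu_{J,m}$ whose masses add up to at most one. Adding the same measure to $\mu_{J,0}$ and $\mu_{J,2}$, we make the sum exactly one. The four measures then form a probability on $\Gamma':=\Gamma\times\ZZ_4$. Choose $b:[0,1)\to\Gamma'$ having this distribution on each $J\in\D_K$. The character $\chi'(z,m):=i^m\chi(z)$ satisfies $\av{r_j\,\chi'\circ b}_J=\frac12d_J(\chi)$ for $J\in\D_j$, $j<K$. We use the notation of the Lemma for the group $\Gamma'$, which has at most $e^{2K}$ elements.

Let $R:=\lceil22/\eps_K\rceil$. Because $a<1$, we have $(4R+1)\log R=o(\log_3K)$, and so
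\begin{equation}\label{e.size}
B=(\log K)^{o(1)},\qquad B^{21+5B^5}=K^{o(1)}\qquad\text{as $K\to\infty$.}
\end{equation}
Suppose that $K$ is large and that $G:=\{V>\eps_KK\}$ has measure greater than $e^{-\sqrt K}$. Choose the characters $\chi_x$, constant on the intervals of $\D_K$, so that $\sum_{j<K}\abs{d_j(x)}\ge11K/R$ on $G$. We shrink $G$ twice.

Let $\ell_s:=B^{21+5s}$. By orthogonality, for each $x\in G$ and each $j$,
\[
\sum_{0\le s<B^5}\norm{E_{j+\ell_{s+1}}F_x-E_{j+\ell_s}F_x}_{J_j(x)}^2\le1.
\]
So for each $x$ there is an $s<B^5$ for which these terms, summed over $j<K$, are at most $KB^{-5}$. Keep a proportion at least $B^{-5}$ of $G$ on which the same $s$ works, and take $\ell=\ell_s$ in \eqref{e.par}. By \eqref{e.size}, $p$ and $L$ are $K^{o(1)}$. For each remaining $x$, at most $K/B$ indices $j<K$ fail to be stable. Hence $\sum_{j<K}c_j(x)\ge10K/R$.

Let $T(x)$ be the set of multiples $k$ of $p$ in $[0,K-L]$ for which the inequalities \eqref{e.rich} hold at $x$. Starting from $0$, move from $k$ to $k+p$ if $k\in T(x)$, and otherwise to a point $k+l_i$ for which \eqref{e.rich} fails. Stop once past $K-L$. Since $c_j\le1$, this shows that
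\[
10K/R\le p\,\#T(x)+5K/R+L,
\]
and so $p\,\#T(x)\ge4K/R$. There are at most $2^{K/p}$ possible sets $T(x)$. Keep the largest part of $G$ on which $T(x)$ is a fixed set $T$. Now
\[
\abs G\ge e^{-\sqrt K}B^{-5}2^{-K/p}\ge e^{-K/p}.
\]
Define $\Phi_k$ with this $G$. By \eqref{e.Phi}, $\Phi_K/\Phi_0\le e^{3K/p}$.

On the other hand, Lemma~\ref{l.growth} applies to every $k\in T$. Apply it to the least $k\in T$, obtaining an interval $[k,k+l_i)$. Then apply it to the least element of $T$ beyond that interval, and continue. The intervals so obtained are disjoint and cover $T+[0,p)$, so their total length is at least $4K/R$. As $\Phi_k$ is nondecreasing, $\Phi_K/\Phi_0\ge e^{4K/p}$. This contradiction proves the Theorem.
\end{proof}

To pass to Fourier series we use random grids. Choose $s\in[\frac12,1]$ with density $(s\log2)^{-1}$, and independently $v$ uniform in $[0,1)$. Let $\G_k$ consist of the intervals $s(v+2^{-k}[m,m+1))$, $m\in\ZZ$. From now on $\EE$ and $\PP$ refer to this choice, and $J_k(x)$ is the interval of $\G_k$ containing $x$. Measures on $\TT$ are extended periodically to $\RR$. Let $M\mu(x)$ be the supremum of $\abs\mu(I)/\abs I$ over intervals $I\ni x$ of length at most $2$.

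\begin{lemma}\label{l.kernel}
For each $K\ge2$ there is an odd function $H_K$ such that
\begin{equation}\label{e.H}
H_K(y-x)=\EE\sum_{k<K}\sum_{J\in\G_k}\frac{\ind J(x)h_J(y)}{\abs J},
\end{equation}
and for every real measure $\mu$ on $\TT$ and $0\le n\le2^K$,
\begin{equation}\label{e.S}
\abs{S_n\mu(x)}\le C\Bigl\lvert\int_\RR H_K(y-x)e^{2\pi iny}\,d\mu(y)\Bigr\rvert+\rho(x).
\end{equation}
Here $\rho$ does not depend on $n$, $0\le\rho\le CM\mu$, and $\int_0^1\rho\le C\norm\mu$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the odd function equal to $\max(0,\min(u,1-u))$ for $u\ge0$. For fixed $s$ and $k$, the relative position of $x$ in $J=J_k(x)$ is uniformly distributed, so the mean of $h_J(y)$ is $\kappa((y-x)/\abs J)$. Thus \eqref{e.H} holds with $H_K(0)=0$ and
\[
(\log2)H_K(t)=\int_{2^{-K}}^1\kappa(t/s)\,\frac{ds}{s^2}=\frac1t\int_{\abs t}^{2^K\abs t}\kappa(u)\,du.
\]
This is $O(2^K)$ for $\abs t\le2^{-K}$, it is $1/(4t)+O(1)$ for $2^{-K}\le\abs t\le1$, and it vanishes for $\abs t\ge1$. The Dirichlet kernel is $O(2^K)$, and equals $\sin(2\pi nt)/(\pi t)+O(1)$ for $\abs t\le\frac12$. As $\mu$ is real, \eqref{e.S} follows with $\rho(x)=C\norm\mu+C2^K\abs\mu([x-2^{-K},x+2^{-K}])$.
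\end{proof}

In both applications $\Gamma=\ZZ/4^K\ZZ$. We write $[y]:=\lfloor4^Ky\rfloor\bmod4^K$, and use
\begin{equation}\label{e.round}
\abs{e^{2\pi iny}-e^{2\pi in[y]/4^K}}\le2\pi2^{-K},\qquad0\le n\le2^K.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.hardy}]
We may assume that $\mu\ge0$. Fix $\Lambda>0$ and let $\Omega:=\{x\in[0,1)\mid M\mu(x)\le\Lambda\}$. Its complement in $[0,1)$ has measure at most $C\norm\mu/\Lambda$. For a fixed grid and $K\ge K_0$ put
\[
U_K(x):=\max_{0\le n\le2^K}\sum_{k<K}\frac1{\abs{J_k(x)}}\Bigl\lvert\int h_{J_k(x)}(y)e^{2\pi iny}\,d\mu(y)\Bigr\rvert.
\]
Clearly $U_K\le\Lambda K$ on $\Omega$. We claim that for a suitable $C_1$ the set $N_K:=\{x\in\Omega\mid U_K(x)>C_1\Lambda\eps_KK\}$ satisfies
\begin{equation}\label{e.N}
\abs{N_K}\le3Ke^{-\sqrt K}\norm\mu/\Lambda.
\end{equation}

Consider the maximal intervals $I\in\bigcup_{k<K}\G_k$ which meet $\Omega$ and have $\mu(I)>\Lambda\abs I/K$. They lie in $(-1,2)$, so their total length is at most $3K\norm\mu/\Lambda$. For $x\in\Omega$, the intervals $J_k(x)$ contained in no such $I$ contribute at most $\Lambda$ to $U_K(x)$.

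Over each $I$ we define a martingale of measures of depth $K$. If $J$ meets $\Omega$, or is half of an interval that does, let $\mu_J$ be the image of $(2\Lambda\abs J)^{-1}\mu|_J$ under $y\mapsto[y]$. Otherwise let $\mu_J$ be the measure assigned to the parent of $J$. The conditions of Definition~\ref{d.mart} hold. By \eqref{e.round},
\[
U_K(x)\le\Lambda+2\Lambda V(x)+2\pi K2^{-K}\Lambda,\qquad x\in\Omega\cap I.
\]
Theorem~\ref{t.principle}, summed over $I$, now gives \eqref{e.N}.

By Lemma~\ref{l.kernel}, for $x\in\Omega$ and $n\le2^K$,
\[
\abs{S_n\mu(x)}\le C\,\EE U_K(x)+C\Lambda\le C\Lambda\bigl(\eps_KK+K\,\PP(x\in N_K)\bigr).
\]
By \eqref{e.N}, the function $\sum_{K\ge K_0}K\,\PP(x\in N_K)$ has integral at most $C\norm\mu/\Lambda$. So it is at most one outside a set of that measure. At the remaining points of $\Omega$, take the least $K\ge K_0$ with $n\le2^K$, to get
\[
\abs{S_n\mu(x)}\le C\Lambda\frac{\log n}{(\log_4n)^a}\qquad\text{for all $n\ge2$.}
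\]
This is the weak--type inequality. The second assertion follows on applying it with a larger $a<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dini}]
We first show that for real $f\in L^1(\TT)$ and $K\ge K_0$, with $\Omega:=\{x\in[0,1)\mid Mf(x)\le1\}$,
\begin{equation}\label{e.L1}
\int_\Omega\max_{n\le2^K}\abs{S_nf}\;dx\le C\eps_KK\norm f_1+CKe^{-\sqrt K}.
\end{equation}
By \eqref{e.S} it is enough to bound
\[
\iint g(x)H_K(y-x)e^{2\pi in(x)y}f(y)\,dy\,dx
\]
for measurable $n(x)\in\{0,\dots,2^K\}$ and $\abs g\le\ind\Omega$. Since $H_K$ is odd, we may use \eqref{e.H} with $x$ and $y$ exchanged. The modulus of the integral is then at most
\begin{equation}\label{e.dual}
\EE\int\abs{f(y)}\sum_{k<K}\frac1{\abs{J_k(y)}}\Bigl\lvert\int h_{J_k(y)}(x)g(x)e^{2\pi in(x)y}\,dx\Bigr\rvert\;dy.
\end{equation}

Fix the grid and one of the at most three $I\in\G_0$ that meet $\Omega$. For $J\subset I$ let $\mu_J$ be the image of $\abs J^{-1}g\,dx$ on $J$ under $x\mapsto n(x)\bmod4^K$. This is a martingale of measures. By \eqref{e.round}, the sum in \eqref{e.dual} is at most $V(y)+2\pi K2^{-K}$ for $y\in I$.

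Partition $I$ into the maximal intervals of $\bigcup_{k\le K}\G_k$ which miss $\Omega$, and the intervals of $\G_K$ which meet $\Omega$. On each of these $V$ is constant, and $\abs f$ has average at most $2$. Therefore, by Theorem~\ref{t.principle},
\[
\int_I\abs fV\;dy\le\eps_KK\norm f_1+2K\abs{\{V>\eps_KK\}}\le\eps_KK\norm f_1+2Ke^{-\sqrt K}.
\]
This proves \eqref{e.L1}.

Now let $f$ satisfy \eqref{e.dini}; we may take it to be real. Put $K_i:=2^iK_0$. By Jackson's theorem \cite{zygmund} there are real trigonometric polynomials $P_i$ of degree at most $2^{K_i}$ with $\norm{f-P_i}_1\le C\omega(f,2^{-K_i})$. Let $f_i:=P_i-P_{i-1}$. For $i\ge2$, the part of the integral \eqref{e.dini} between $2^{-K_{i-1}}$ and $2^{-K_{i-2}}$ is at least $C^{-1}\eps_{K_i}K_i\,\omega(f,2^{-K_{i-1}})$. Hence
\[
\sum_{i\ge1}\eps_{K_i}K_i\norm{f_i}_1<\infty.
\]
By \eqref{e.L1}, the function $\sum_i\ind{\{Mf_i\le1\}}\sup_n\abs{S_nf_i}$ is integrable on $\TT$. Also $\sum_i\abs{\{x\in\TT\mid Mf_i(x)>1\}}\le C\sum_i\norm{f_i}_1<\infty$. It follows that $\sum_i\sup_n\abs{S_nf_i(x)}<\infty$ for almost every $x$. By dominated convergence for series,
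\[
S_nf(x)=S_nP_0(x)+\sum_{i\ge1}S_nf_i(x)\longrightarrow P_0(x)+\sum_{i\ge1}f_i(x)=f(x)
\]
almost everywhere.
\end{proof}

\section{Counterexample}

We show that Theorem~\ref{t.principle} fails for a group of size $2^{8K^2}$. The example is in the spirit of the divergence constructions in \cite{konyagin,bochkarev}. Let $K\ge7$, and let $\Gamma$ be the group of arrays $z=(z_{k,m})$, $0\le k<K$, $1\le m\le8K$, with entries in $\ZZ_2$. Return to the dyadic intervals of $[0,1)$, and give each of them an independent, uniformly distributed label $m(J)\in\{1,\dots,8K\}$.

Let $b(y)$ have the entry $1$ at the places $(k,m(J_k(y)))$ for which $r_k(y)=-1$, and $0$ elsewhere. Let $\mu_J$ be the distribution of $b$ on $J$. For $x\in[0,1)$ take the character
\[
\chi_x(z):=\prod_{k<K,\ r_k(x)=1}(-1)^{z_{k,m(J_k(x))}}.
\]
There are at most $2^K$ of these.

If $y\in J_k(x)\setminus J_{k+1}(x)$, then $\chi_x(b(y))=-r_k(x)$ unless $m(J_j(x))=m(J_j(y))$ for some $k<j<K$. The exception has probability at most $1/8$. So the average $a_k(x)$ of $\chi_x\circ b$ over $J_k(x)\setminus J_{k+1}(x)$ satisfies $\EE\abs{a_k(x)+r_k(x)}\le1/4$, the expectation being over the labels. Since $\int_0^1\abs{r_k-r_{k+1}}=1$, we get
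\[
\EE\int_0^1\abs{a_k-a_{k+1}}\;dx\ge\frac12,\qquad0\le k\le K-2.
\]
Comparing both averages with the average over $J_{k+1}(x)$ shows that
\[
\abs{a_k(x)-a_{k+1}(x)}\le2\abs{d_{J_k(x)}(\chi_x)}+\abs{d_{J_{k+1}(x)}(\chi_x)}.
\]
Thus $\int_0^1V\ge(K-1)/6\ge K/7$ for some choice of labels. As $V\le K$,
\[
\abs{\{x\in[0,1)\mid V(x)>K/14\}}\ge1/14.
\]
The same martingale, continued to depth $4K^2$, satisfies the size hypothesis of Theorem~\ref{t.principle}. So the threshold $\eps_KK$ in that Theorem cannot be lowered to $\sqrt K/28$.

\end{document}
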